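\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\fm}{\mathfrak m}
\newcommand{\MW}{\mathrm K^{\mathrm{MW}}}
\newcommand{\hMW}{\widehat{\mathrm K}^{\mathrm{MW}}}
\newcommand{\KM}{\mathrm K^{\mathrm M}}
\newcommand{\KW}{\mathrm K^{\mathrm W}}
\newcommand{\F}{\mathrm F}
\newcommand{\St}{\mathrm S}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\chark}{\operatorname{char}}
\newcommand{\dlog}{\operatorname{dlog}}
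\newcommand{\mot}{\mathrm{mot}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title[Framed correspondences in mixed characteristic]{Framed correspondences and the zeroth stable motivic homotopy group in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We identify $H^0(\Z F(\Delta^\bullet_R,\Gm^{\wedge n}))$ with Milnor--Witt $K$-theory for every regular local ring $R$ that is ind-smooth over a field or a Dedekind domain, or in which $2$ is invertible. We also prove Morel's theorem on the zeroth homotopy groups of the motivic sphere for all local rings of smooth schemes over a Dedekind domain. The main step is the integral Nesterenko--Suslin theorem in mixed characteristic.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Framed correspondences and Morel's theorem}
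Garkusha and Panin \cite{GP} turned Voevodsky's framed correspondences into an explicit model of the motivic sphere spectrum $\Sph$ over a perfect field $k$. In this model $\pi_{-n,-n}(\Sph)(k)$, $n\geq0$, becomes the group
\[\F_n(k)=H^0(\Z F(\Delta^\bullet_k,\Gm^{\wedge n})).\]
Neshitov \cite{Nes} proved that $\F_n(k)\simeq\MW_n(k)$ in characteristic zero, and Druzhinin and Kylling \cite{DK} proved it for perfect fields of odd characteristic. For these fields one obtains a new proof of Morel's theorem $\pi_{-n,-n}(\Sph)(k)\simeq \MW_n(k)$ \cite{Mo}. We replace the field by a regular local ring.

Call a local ring \emph{essentially smooth} if it is a local ring of a smooth scheme over a field or a Dedekind domain, and \emph{ind-smooth} if it is a filtered colimit of such rings along local homomorphisms. Every discrete valuation ring is essentially smooth. Every unramified regular local ring is ind-smooth by Popescu's theorem. For a local ring $(R,\fm)$ put $R(t)=R[t]_{\fm R[t]}$ and, following Kerz \cite{Ke2},
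\[\hMW_n(R)=\operatorname{eq}\bigl(\MW_n(R(t))\rightrightarrows\MW_n(R(t_1,t_2))\bigr).\]
This is $\MW_n(R)$ if $R$ is a field or has infinite residue field.

\begin{theorem}\label{th:A}
Let $R$ be an ind-smooth local ring, or any regular local ring in which $2$ is invertible. Sending a symbol $[a_1]\cdots[a_n]$ to the point $(a_1,\dots,a_n)$ gives a graded ring isomorphism
\[\hMW_{\geq0}(R)\simeq H^0(\Z F(\Delta^\bullet_R,\Gm^{\wedge *})).\]
\end{theorem}

\begin{theorem}\label{th:B}
Let $R$ be an ind-smooth local ring. For all $n\in\Z$ we have
\[\pi_{-n,-n}(\Sph)(R)\simeq\hMW_n(R),\qquad \pi_{i-n,-n}(\Sph)(R)=0\quad(i<0).\]
\end{theorem}

Theorem \ref{th:B} determines the Zariski and Nisnevich homotopy sheaves of $\Sph$ in degrees $\leq 0$ over every Dedekind domain. No prime is inverted, and there is no condition on the residue fields or on the ramification of the base. On the way we prove the following statement about the motivic cohomology of Bouis \cite{Bo1}.

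\begin{theorem}\label{th:C}
For every local ring $A$ with infinite residue field, the symbol map $\KM_n(A)\to H^n_\mot(A,\Z(n))$ is an isomorphism.
\end{theorem}

The rings allowed in each section are as follows.
\begin{itemize}
\item In Section \ref{s:descent} the local ring is arbitrary.
\item In Section \ref{s:dvr} it is a discrete valuation ring of mixed characteristic with infinite residue field.
\item In Sections \ref{s:NS}, \ref{s:witt} and \ref{s:sphere} it is essentially smooth with infinite residue field, except in the proof of Theorem \ref{th:C}.
\item In Sections \ref{s:main} and \ref{s:moving} regularity is needed only for injectivity.
\end{itemize}

\subsection{Additional ingredients}
Over a field, the inverse of the symbol map is constructed from residues and transfers. To extend this to local rings one would want the Gersten conjecture for $\KM_n$ of a discrete valuation ring $V$, which is open in mixed characteristic. We neither prove nor use it. Morel's theorem for fields is an input to our proof.

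1. (\textbf{divisibility}) The kernel of $\KM_n(V)\to H^n(V,\Z(n))$ is killed by $(n-1)!$ by \cite{NS}. We show that it is divisible. For this we prove the Gersten conjecture for $\KM_n(V)/\ell$, using the filtration of Bloch--Kato \cite{BK} and a change of uniformizer in the spirit of Gillet \cite{Gil}.

2. (\textbf{reciprocity with modulus}) The passage to higher dimension follows Kerz \cite{Ke1} and L\"uders \cite{Lu}. We need it with coefficients and also for surjectivity. We obtain both from a reciprocity law that allows the divisors of a symbol to meet.

3. (\textbf{Witt $K$-theory}) We adapt the descending induction of Arason--Elman \cite{AE} and Morel \cite{Mo2} to local rings, including those of residue characteristic two.

4. (\textbf{Steinberg relation and moving lemma}) One explicit homotopy, Lemma \ref{lm:exchange}, gives the Steinberg relation over every ring and the Bass--Tate reduction of degrees.

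\subsection{Characteristic two}
Some regularity is needed in Theorem \ref{th:A}, since over $k[\epsilon]/\epsilon^2$ the nonzero symbol $[1+\epsilon]$ is homotopic to zero. The natural statement would cover all regular local rings. We fall short of it for ramified rings of dimension $\geq2$ and residue characteristic $2$ that are not ind-smooth. For these we obtain only surjectivity. We prove Theorem \ref{th:B} only for ind-smooth rings.

\subsection{Other work}
For fields, and for regular local rings containing an infinite field of characteristic $\neq2$, Theorems \ref{th:A} and \ref{th:B} follow from Morel's theorem, the theory of framed motives \cite{GP,DK,EHKSY,DKO1} and the work of Gille--Scully--Zhong \cite{GSZ}. A presentation by symbols over a deeper base was posed as a problem in \cite[\S1.1]{DKO1}. Bachmann and {\O}stv{\ae}r \cite{BO} computed $\pi_{0,0}(\Sph)$, localized at $2$, over $\Z[1/2]$ and similar number rings. The closest result is due to R\"ondigs \cite{Ro}, who proves Morel's theorem for $\Z$ and for $\Z_{(p)}$, $p>5$. His global computation for $\Z$ is not contained in our local one.

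Theorem \ref{th:C} is due to Nesterenko--Suslin \cite{NS} and Totaro for fields, and to Kerz \cite{Ke1} and Elmanto--Morrow \cite{EM} in equal characteristic. In mixed characteristic it was known for henselian rings with finite coefficients \cite{LM}, \cite[Theorem 2.21]{Bo2}.

The proof of Theorem \ref{th:B} uses the recent preprints of Bachmann--Hopkins \cite{BH} and R\"ondigs \cite{Ro}. Theorems \ref{th:A} and \ref{th:C} do not depend on them.

\subsection{Notation and conventions}\label{ss:not}
A semi-local ring is \emph{large} if its residue fields are infinite. A \emph{generic} choice over such a ring is a lift of rational points of given dense open subsets of affine spaces over the residue fields.

The ring $\MW_*(B)$ is generated by $[a]$, $a\in B^\times$, of degree $1$ and a central element $\eta$ of degree $-1$. The relations are $[a][1-a]=0$, $[ab]=[a]+\la a\ra[b]$ and $\eta h=0$, where $\la a\ra=1+\eta[a]$ and $h=1+\la-1\ra$. Put $\KM_*=\MW_*/\eta$ and $\KW_*=\MW_*/h$. If $B$ is large, then $[a][-a]=0$, $\la a^2\ra=1$ and $[a][b]=-\la-1\ra[b][a]$ \cite[\S4]{Sch}.

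Write $\pi_i(\mathcal E)_n(B)=[S^i,\mathcal E\wedge\Gm^{\wedge n}]_{\mathbf{SH}(B)}$ and $\St_n(B)=\pi_0(\Sph)_n(B)=\pi_{-n,-n}(\Sph)(B)$. Write $H^{i,n}$ for the cohomology represented by Spitzweck's spectrum $H\Z$ \cite{Sp}. On essentially smooth rings it agrees with the higher Chow groups of Bloch and Levine and has their localization sequence \cite{Gei}. There is a ring homomorphism $\MW_*(B)\to\St_*(B)$ \cite{Dr}, and it induces $\psi\colon\KM_n(B)\to H^{n,n}(B)$. Voevodsky's lemma gives $\F_*(B)\to\St_*(B)$. All these functors commute with filtered colimits.

We write a framed correspondence as $(Z,\varphi,g)$, where $Z\subset\A^N_B$ has ideal $I$. The classes $[a]\in\F_1(B)$ and $\la a\ra=(0,at)\in\F_0(B)$ map to the elements of $\St_*(B)$ with the same names. The classes $\la a\ra$ are central and multiplicative in $a$. The following standard facts \cite{GP,Nes} come from linear homotopies and hold over any ring.
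\begin{itemize}
\item[(H1)] The class of $(Z,\varphi,g)$ depends only on $\varphi$ modulo $I^2$ and $g$ modulo $I$.
\item[(H2)] It is unchanged by elementary matrices acting on $\varphi$, and by substitutions $t_i\mapsto t_i+p$ with $p$ independent of $t_i$.
\item[(H3)] Multiplying one $\varphi_i$ or one $t_i$ by $a\in B^\times$ multiplies it by $\la a\ra$.
\end{itemize}
For monic $f\in B[t]$ let $\cO_f=(1+fB[t])^{-1}B[t]$. Composition with the correspondence $(Z(f),f,t)$ defines $\Tr_f\colon\F_*(\cO_f)\to\F_*(B)$, and similarly for $\pi_i(\Sph)_*$. It satisfies the projection formula and the following rules.
\begin{itemize}
\item[(T1)] $\Tr_{t-a}y=y(a)$, and $\Tr_{fg}y=\Tr_f(\la g\ra y)+\Tr_g(\la f\ra y)$ if $f,g$ are comaximal.
\item[(T2)] If $y$ is defined over $B[t,1/D]$, then $\Tr_fy$ depends only on $\deg f$ and on $f$ modulo $D$.
\item[(T3)] If $y$ is a polynomial in classes $[a]$ and $\la a\ra$, then $\Tr_fy$ depends only on the entries modulo $f$.
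\end{itemize}

\section{Finite descent}\label{s:descent}

In this section we remove finite residue fields. The argument combines those of \cite[\S2]{DK} and \cite{Ke2}.

\begin{lemma}\label{lm:descent}
Let $R$ be a local ring, and let $\mathcal F$ be $\F_n$ or $\pi_i(\Sph)_n$. Then $\mathcal F(R)$ is the equalizer of $\mathcal F(R(t))\rightrightarrows\mathcal F(R(t_1,t_2))$. If $R$ is large, this holds for every functor that commutes with filtered colimits.
\end{lemma}
\begin{proof}
An element $x$ of the equalizer is defined over $R[t,1/g]$ and satisfies $x(t_1)=x(t_2)$ over $R[t_1,t_2,1/G]$, for some $g,G\not\equiv0$ modulo $\fm$. If $R$ is large, then $x$ is the image of $x(a)$ for generic $a\in R$. Evaluation at $a$ also proves injectivity.

Otherwise take a monic $f$ whose reduction is irreducible of large degree $d$. Then $\Tr_fx$ is defined, and its image in $\mathcal F(R(t))$ is $d_\epsilon x$, where $d_\epsilon=\Tr_f(1)=\sum_{i<d}\la(-1)^i\ra$. Since $(d+1)_\epsilon-d_\epsilon$ is invertible, $x$ comes from $\mathcal F(R)$. In the same way, an element of $\mathcal F(R)$ that dies over $R(t)$ is killed by $d_\epsilon$ and by $(d+1)_\epsilon$, so it is zero.
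\end{proof}

Thus it suffices to prove our theorems for the large rings $R(t)$ and $R(t_1,t_2)$. For ind-smooth $R$ we may also pass to filtered colimits. A discrete valuation ring is the union of its intersections with finitely generated subfields. So we may assume that $R$ is large and essentially smooth, that its fraction field is finitely generated, and that it dominates a base which is a field or a discrete valuation ring of mixed characteristic.

\section{Milnor $K$-theory of a discrete valuation ring}\label{s:dvr}

In this section $V$ is a large discrete valuation ring of mixed characteristic $(0,p)$. It has fraction field $K$, residue field $k$, valuation $v$ and uniformizer $\varpi$, and we put $U^m=1+\varpi^mV$. Here and in Section \ref{s:NS} we write $K_*$ for $\KM_*$. We use the following consequence of \cite{DS,vdK} and Quillen's localization sequence.
\begin{itemize}
\item[(DS)] For a large semi-local principal ideal domain $B$, the group $K_2(B)$ maps isomorphically onto the kernel of the tame symbols on $K_2(\operatorname{Frac}B)$.
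\end{itemize}

\begin{proposition}\label{pr:modl}
For every prime $\ell$ the map $K_n(V)/\ell\to K_n(K)/\ell$ is injective.
\end{proposition}

Let $\Lambda=K_*(V)\oplus K_*(V)\Pi$ be the graded-commutative ring with $\deg\Pi=1$ and $\Pi^2=\{-1\}\Pi$. For $a=w\varpi^m$ with $w\in V^\times$ put $\{a\}=\{w\}+m\Pi$. Then $\{a\}\{-a\}=0$, and $K_*(K)$ is the quotient of $\Lambda$ by the elements $\{1-a\}\{a\}$ with $v(a)>0$.

For $u\in U^1$ let $\lambda(u)\in K_2(V)$ be the lift of $\{u,\varpi\}$, and put $r_u=\{u\}\Pi-\lambda(u)$. By (DS), $r_u$ is additive in $u$, and $\{1-a\}\{a\}=v(a)\,r_{1-a}$. The group $U^1$ is generated by the elements $1-s$ with $v(s)=1$. For these, $r_{1-s}\{-s\}=0$, so $r_{1-s}\Pi\in r_{1-s}K_*(V)$. Therefore
\begin{equation}\label{eq:ker}
\ker(\Lambda\to K_*(K))=\sum_{u\in U^1}r_uK_*(V).
\end{equation}

Let $\cU$ be the quotient of the right $K_*(K)$-module $U^1\otimes K_*(K)$ by the submodule generated by
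\[\text{(U1)}\quad e(a)=(1-a)\otimes\{a\}\quad(v(a)>0),\qquad\qquad\text{(U2)}\quad u\otimes\{u'\}+u'\otimes\{u\}.\]
For $v(s),v(t)>0$ put $\alpha=(1-s)/(1-st)$ and $\beta=(1-t)/(1-st)$. Then $1-t\alpha=\beta$, and therefore
\begin{equation}\label{eq:st}
e(t\alpha)=e(t)-(1-st)\otimes\{t\}+\beta\otimes\{\alpha\}.
\end{equation}

\begin{lemma}\label{lm:iota}
The formula $\iota(u\otimes(y+\Pi y'))=\{u\}y+\lambda(u)y'$, for $y,y'\in K_*(V)$, defines a $K_*(V)$-linear map $\iota\colon\cU\to K_*(V)$. The image of $\iota(u\otimes\xi)$ in $K_*(K)$ is $\{u\}\xi$.
\end{lemma}
\begin{proof}
The formula defines $\iota$ on $U^1\otimes\Lambda$. For a uniformizer $s$ let $\epsilon_s\colon\Lambda\to K_*(V)$ be the $K_*(V)$-algebra map killing $\{s\}$. Then $\iota((1-s)\otimes\xi)=\{1-s\}\epsilon_s(\xi)$.

Let $s'=ws$, where $w$ and $1-w$ are units. Multiplying by $\{w\}$ the Steinberg relation for
\begin{equation}\label{eq:three}
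\frac{1-s'}{1-w}+\frac{-w(1-s)}{1-w}=1
\end{equation}
gives $\{1-s,1-s',w\}=0$ in $K_3(V)$. Now $\epsilon_s(r_{1-s'})=\{1-s',w\}$, and $\epsilon_s-\epsilon_{s'}$ takes values in $\{w\}K_*(V)$. Hence $\iota$ kills $u\otimes r_{u'}\Lambda$ and the multiples of (U2) when $u=1-s$ and $u'=1-s'$. For fixed $s$ these $u'$ generate $U^1$. By bilinearity and \eqref{eq:ker}, $\iota$ descends to $U^1\otimes K_*(K)$ and kills the multiples of (U2).

It kills the multiples of $e(a)$ for $v(a)=1$, because $\epsilon_a\{a\}=0$. Adding \eqref{eq:st} to the same identity with $s$ and $t$ exchanged gives
\[e(st)\equiv e(s)+e(t)-e(t\alpha)-e(s\beta)\quad\text{modulo (U2)}.\]
Induction on $v(a)$ finishes the proof.
\end{proof}

\begin{lemma}\label{lm:deep}
Let $z\in\cU/\ell$ have image zero in $K_*(K)/\ell$. Then $z$ is a sum of elements $u\otimes\xi$ in which $u$ is the $\ell$-th power of a principal unit of the henselization $K^h$.
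\end{lemma}
\begin{proof}
For $\ell\neq p$ every $u\in U^1$ has this property. Let $\ell=p$ and $e'=pv(p)/(p-1)$. Every $u\in U^m$ with $m>e'$ has the property. Filter $\cU/p$ and $K_*(\widehat K)/p$ by the images of $U^m\otimes K_*(K)$ and $U^m\otimes K_*(\widehat K)$. It suffices to show that $\gr^m(\cU/p)\to\gr^m(K_*(\widehat K)/p)$ is injective for $1\leq m\leq e'$.

By \eqref{eq:st} and (U2), the element $(1-t)\otimes\{1-s\}$ has filtration at least $v(s)+v(t)$. So $x\otimes\xi\mapsto(1-\varpi^m\tilde x)\otimes\xi$ is a surjection
\[k\otimes\bigl(K_*(k)\oplus K_*(k)\Pi\bigr)\to\gr^m(\cU/p).\]
In the source $x\otimes\{-1\}\xi=0$. By (U1), $x\otimes\{x\}\xi$ has the same image as $-mx\otimes\Pi\xi$, which is additive in $x$. By the presentation of differential forms in \cite[Lemma 4.2]{BK}, the surjection factors through $\Omega^*_k\oplus\Omega_k^{*-1}$. It kills the elements $(d\omega,\pm m\omega)$ and $(0,d\omega)$. It also kills the forms $x\dlog y_1\cdots\dlog y_j$ in either summand whenever $1-\varpi^m\tilde x\in(U^1)^pU^{m+1}$. If $p\mid m<e'$, this applies to all $x\in k^p$. If $m=e'$, it applies to all $x=x_0^p+ax_0$, where $a$ is the residue of $p/\varpi^{v(p)}$.

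Let $Z$ denote the closed forms and $C$ the Cartier operator. The quotient of $\Omega^*_k\oplus\Omega_k^{*-1}$ by the elements just listed is
\[\Omega^*_k\ \ (p\nmid m),\qquad \Omega^*_k/Z\oplus\Omega^{*-1}_k/Z\ \ (p\mid m<e'),\qquad\Omega^*_k/(1+aC)Z\oplus\Omega^{*-1}_k/(1+aC)Z\ \ (m=e').\]
By the theorem of Bloch and Kato \cite[\S\S4--5]{BK} (see also \cite{Na}), these groups map isomorphically onto $\gr^m(K_*(\widehat K)/p)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:modl}]
We work modulo $\ell$. Let $x$ lie in the kernel. By \eqref{eq:ker}, $x=\sum r_{u_i}y_i$ in $\Lambda$. Put $z=\sum u_i\otimes y_i$. Comparing the two components of $\Lambda$ gives $\iota(z)=0$ and $x=\pm\iota(z\{\varpi\})$. Since $\iota(z)=0$, we have $x=\pm\iota(z\{s\})$ for \emph{every} uniformizer $s$.

By Lemma \ref{lm:deep} write $z=\sum u'_j\otimes\xi_j$ with $u'_j=w_j^\ell$, where the $w_j$ are principal units of $K^h$. Let $L\subset K^h$ be the finite extension of $K$ that they generate. Choose $g\in L$ of valuation $1$ at the prime defined by $K^h$ and of valuation $0$ at the other primes over $V$. The distinguished prime has ramification index and residue degree $1$, so $s=N_{L/K}(g)$ is a uniformizer.

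All tame symbols of $\{w_j,g\}$ vanish. By (DS), $\{u'_j,s\}=\ell N_{L/K}\{w_j,g\}$ lies in $\ell K_2(V)$. Finally $\xi_j\{s\}=\{s\}y'_j$ for some $y'_j\in K_*(V)$. Hence $\pm x=\sum\iota(u'_j\otimes\{s\})y'_j=0$.
\end{proof}

\section{The Nesterenko--Suslin theorem in mixed characteristic}\label{s:NS}

In this section we prove the following theorem and deduce Theorem \ref{th:C}.

\begin{theorem}\label{th:NS}
Let $R$ be a large essentially smooth local ring with fraction field $E$. Then $\psi\colon K_n(R)\to H^{n,n}(R)$ is an isomorphism, and $K_n(R)/\ell\to K_n(E)/\ell$ is injective for every prime $\ell$.
\end{theorem}

\subsection{Two theorems of Kerz}
Let $A$ be a large regular local ring and $f\in A[t]$ a monic irreducible polynomial. The residue $\partial_f$ is defined on symbols whose entries are units of $\cO_f$ times powers of $f$. It takes values in $K_*(A[t]/f)$, is skew-symmetric, and kills the Steinberg relations among such entries. The residue $\partial_\infty$ is defined in the same way with the parameter $1/t$. We use two results of \cite{Ke1}.
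\begin{itemize}
\item[(K1)] (Theorem 4.5 and \S5.) There are unique homomorphisms $N_f\colon K_n(A[t]/f)\to K_n(A)$ with the following property: $\partial_\infty\xi+\sum_fN_f\partial_f\xi=0$ for every symbol $\xi$ whose entries are products of constants and powers of pairwise comaximal monic irreducible polynomials.
\item[(K2)] (Theorem 3.1.) Let $\cO_0\subset\cO$ be a local extension of large regular local rings, and let $0\ne f\in\cO_0$ satisfy $\cO_0/f=\cO/f$. Then the sequence
\[K_n(\cO_0)\to K_n(\cO)\oplus K_n(\cO_0[1/f])\to K_n(\cO[1/f])\to0\]
is exact.
\end{itemize}
The uniqueness in (K1) holds because every family of residues is realized by a sum of such symbols. Hence $N_{t-a}$ is the identity, and $N_f$ commutes with the extension $A\to A(c)$ by a variable $c$. The Gysin transfers $\tr_f$ in motivic cohomology \cite{DJK} satisfy the same reciprocity law, by localization on $\PP^1_A$. Therefore $\psi N_f=\tr_f\psi$.

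\subsection{Discrete valuation rings}
We keep the notation of Section \ref{s:dvr}.

\begin{lemma}\label{lm:tors}
Every element of $H^{n,n}(V)$ killed by $\ell$ is the image under $\psi$ of an element killed by $\ell$.
\end{lemma}
\begin{proof}
Let $V'$ be the normalization of $V$ in $K'=K(\mu_\ell)$, with residue fields $k_i$. The degree $[K':K]$ is prime to $\ell$, and the extensions $k_i/k$ are separable. As $k$ is infinite, $V'=V[t]/f$ for some $f$. Since $\psi N_f=\tr_f\psi$, it suffices to prove the lemma for $V'$.

Choose uniformizers $\varpi_i$ of the maximal ideals $\fm_i$ with $\varpi_i\equiv1$ modulo $\fm_j$ for $j\neq i$. By (DS), the symbols $\{\varpi_i,\varpi_j\}$ for $i\ne j$, and $\{\varpi_i,u\}$ for units $u\in1+\fm_i$, come from $K_2(V')$. Such units generate the kernel of $K_*(V')\to K_*(k_i)$. It follows that $K_*(K')$ is generated over $K_*(V')$ by $1$ and the $\{\varpi_i\}$, and that
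\[K_*(V')\to K_*(K')\to\textstyle\bigoplus_i K_{*-1}(k_i)\to0\]
is exact.

Let $\tau\in H^{0,1}(V';\Z/\ell)$ be a primitive $\ell$-th root of unity. By the norm residue theorem, $H^{n-j,n}(L;\Z/\ell)=\tau^jK_{n-j}(L)/\ell$ for $L=K'$, and also for $L=k_i$ if $\ell\neq p$. If $\ell=p$, then $H^{n-j,n}(k_i;\Z/p)=0$ for $j\neq0$ \cite{GL}. In both cases the localization sequence identifies $H^{n-1,n}(V';\Z/\ell)$ with the kernel of the residues on $\tau K_{n-1}(K')/\ell$. So these groups are generated over $K_*(V')$ by $\tau$ and, when $\ell=p$, by the classes $\tau\{\varpi_i\}\in H^{1,2}(V';\Z/p)$.

The Bockstein maps $H^{n-1,n}(V';\Z/\ell)$ onto the $\ell$-torsion of $H^{n,n}(V')$. This torsion is therefore generated over $K_*(V')$ by $\ell$-torsion elements of weights $1$ and $2$. In these weights $\psi$ is bijective, by (DS) and localization.
\end{proof}

\begin{proposition}\label{pr:dvr}
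The map $\psi\colon K_n(V)\to H^{n,n}(V)$ is an isomorphism.
\end{proposition}
\begin{proof}
Let $n\geq1$. Suppose that $\psi(x)=\ell y$. Since $H^{n,n}(K)=K_n(K)$, Proposition \ref{pr:modl} gives $x=\ell x'$. By Lemma \ref{lm:tors} we can change $x'$ by an $\ell$-torsion element so that $\psi(x')=y$. Thus $\ker\psi$ is divisible and $\operatorname{coker}\psi$ is torsion-free.

By localization, $H^{i,n}(V)=0$ for $i>n$. There is a cofibre sequence $\Sigma^{2,1}\mathrm{kgl}\to\mathrm{kgl}\to H\Z$ \cite{Ba}, and $\pi_i(\mathrm{kgl})_*(V)=0$ for $i<-1$ by stable connectivity \cite{DKO2}. These facts give first $\pi_{-1}(\mathrm{kgl})_*(V)=0$ and then $\pi_0(\mathrm{kgl})_n(V)=H^{n,n}(V)$. So the product map from $K_n(V)$ to Quillen's group $K_n^Q(V)$ factors through $\psi$. Its kernel is killed by $(n-1)!$ \cite[Theorem 4.1]{NS}. Hence $\ker\psi=0$.

The Chern class $c_n\colon K^Q_n(V)\to H^{n,n}(V)$ is rationally surjective, since it equals $\pm(n-1)!$ times a component of the Chern character. It factors through $H_n(GL(V))$. By \cite[Theorem 3.25]{NS} this group equals $H_n(GL_n(V))$, and it is generated by the image of $H_n(GL_{n-1}(V))$ and the products of $n$ classes from $H_1(GL_1(V))$. The class $c_n$ vanishes on the former. By the Whitney formula it takes the latter to the elements $\pm\psi\{a_1,\dots,a_n\}$. So $\operatorname{coker}\psi$ is torsion, and hence zero.
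\end{proof}

\subsection{Reciprocity with modulus}
Let $A$ be a large regular local ring and $P\in A[t]$ a monic polynomial of positive degree. Let $\mathcal P$ be a finite set of monic irreducible polynomials that are comaximal with $P$ and with each other. Let $\Gamma$ be the multiplicative group generated by $A^\times$, $\mathcal P$ and the prime factors of $P$. On tensors with entries in $\Gamma$ put
\[\Sigma=\partial_\infty+\sum_{f\in\mathcal P}N_f\partial_f.\]
The value of $\Sigma$ on a given tensor does not change when $\mathcal P$ is enlarged.

\begin{lemma}\label{lm:rec}
Let $a_1,\dots,a_r$ be monic prime factors of $P$, possibly repeated, and let $a_{r+1},\dots,a_n\in\Gamma$ be units of $\cO_P$. Suppose that $\theta,1-\theta\in\Gamma$ and $1-\theta\in Pa_1\cdots a_r\cO_P$. Then $\Sigma\{\theta,a_1,\dots,a_n\}=0$.
\end{lemma}
\begin{proof}
We use induction on $r$, for all $A$ at once. The case $r=0$ is (K1). Let $r>0$. We may replace $A$ by $A(c)$, since $K_n(A)\to K_n(A(c))$ is injective. Put
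\[a=a_r,\qquad b=\frac{1-\theta}{a},\qquad\theta_1=1-cb,\qquad y=\frac{a-c}{\theta_1},\qquad\theta_2=\frac\theta{\theta_1}=1-yb.\]
Write $b=b_1/b_2$ in lowest terms. Then $b_1$ and $b_2$ are comaximal, and $b_1$ is not constant. The polynomials $a-c$ and $b_2-cb_1$ have invertible leading coefficients. Their reductions modulo $\fm$ are irreducible, and their roots are transcendental over the residue field of the original ring. The reductions are not proportional, for otherwise $ab\equiv1$ and $\theta\equiv0$ modulo $\fm$. So we may add both polynomials, made monic, to $\mathcal P$.

Now $b,c,y,\theta_1,\theta_2\in\Gamma$. The Steinberg relations for $\theta,\theta_1,\theta_2$ give
\[\{\theta,a\}=-\{\theta,b\}=-\{\theta_1,b\}-\{\theta_2,b\}=\{\theta_1,c\}+\{\theta_2,y\}.\]
The elements $c$ and $y$ are units of $\cO_P$, and $1-\theta_i\in Pa_1\cdots a_{r-1}\cO_P$. The induction hypothesis applies to both terms.
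\end{proof}

\begin{lemma}\label{lm:line}
Let $A$ be a large essentially smooth local ring, and let $B=A[t]_{(\fm,t)}$.
\begin{itemize}
\item[(a)] Let $\ell\geq0$. If $x\in K_n(B)/\ell$ dies over $A(t)$, then $x(0)=0$.
\item[(b)] If $y\in H^{n,n}(B)$ lies in the image of $\psi$ over $A(t)$, then $y(0)\in\im\psi$.
\end{itemize}
\end{lemma}
\begin{proof}
There are affine open subschemes $U'\subset U$ of $\PP^1_A$, complementary to divisors finite over $A$, with the following properties. The zero section lies in $U$, the class is defined over $\cO(U)$, and the hypothesis holds over $\cO(U')$. After a projective change of coordinate fixing $0$, we may assume that $\infty\subset U'$. Then $U=\PP^1_A-Z(P)$ with $P$ monic.

Over $A(c)$ put $Q=(P/P(0))^{n+1}$ and $\theta=1-(1+ct)Q$. Then $\theta$ is a constant times $tq$, where $q$ is the monic polynomial proportional to $(1-Q)/t-cQ$. The reduction of $q$ is irreducible with transcendental roots, so $Z(q)\subset U'$. Apply Lemma \ref{lm:rec} with $\mathcal P=\{t,q,t+1/c\}$ to $\{\theta\}x$, expanded multilinearly. We get
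\[x(0)=\deg\theta\cdot x(\infty)-N_q(x|_{Z(q)}).\]
The right side vanishes modulo $\ell$. Specializing $c$ proves (a).

The fibres of $\theta$ over $\PP^1-\{1\}\simeq\A^1$ form a finite flat family contained in $U$. Homotopy invariance gives $y(0)=\deg\theta\cdot y(\infty)-\tr_q(y|_{Z(q)})$. The right side lies in $\im\psi$, and specializing $c$ proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:NS}]
Let $R$ be a local ring of a connected smooth affine $V$-scheme $X\subset\A^N_V$ of relative dimension $d$ with integral special fibre. Here $V$ is a field or a discrete valuation ring of mixed characteristic. The theorem holds for the local ring at the generic point of the special fibre, by Propositions \ref{pr:modl} and \ref{pr:dvr} or by the theorem for fields. So let $f\in\cO(X)$ be nonzero on the special fibre and not invertible in $R$. It suffices to prove two statements:
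\begin{itemize}
\item an element $x\in K_n(R)/\ell$, $\ell\geq0$, that dies over $R[1/f]$ is zero;
\item an element $y\in H^{n,n}(R)$ that equals some $\psi(\sigma)$ over $R[1/f]$ lies in $\im\psi$.
\end{itemize}

Put $A=R$, and let $\cO$ be the local ring of $X_A$ at the closed point $z$ of the diagonal section $\Delta$. Pull $x,y,f,\sigma$ back along $X_A\to X$. Restriction to $\Delta$ recovers $x$ and $y$. Let $\overline Z\subset\PP^N_A$ be the base change of the closure of $Z(f)$ in $\PP^N_V$. Its closed fibre has dimension at most $d-1$.

Choose generic affine-linear functions $T_1,\dots,T_d$ vanishing on $\Delta$. They are \'etale coordinates at $z$, and the linear subspace they define meets the closed fibre of $\overline Z$ only in $z$. So they define a finite morphism $\overline Z\to\PP^d_A$ whose fibre over the closed point of the origin is the reduced point $z$. By Nakayama's lemma, $\cO_0=A[T]_{(\fm,T)}$ surjects onto $\cO/f$. The rings $\cO_0$ and $\cO$ have the same completion. Hence the kernel is generated by one element $f_0\notin\fm\cO_0$, and $f_0\cO=f\cO$.

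By (K2), $x$ comes from some $x_0\in K_n(\cO_0)/\ell$ that dies over $\cO_0[1/f_0]$. Again by (K2), $\sigma=\sigma_1+\sigma_2$ with $\sigma_1$ defined over $\cO$ and $\sigma_2$ over $\cO_0[1/f_0]$. By Nisnevich excision, $y-\psi\sigma_1$ and $\psi\sigma_2$ glue to a class $y_0\in H^{n,n}(\cO_0)$. Restrict $x_0$ and $y_0$ to a generic line through the origin. On it $f_0$ is nonzero modulo $\fm$, so Lemma \ref{lm:line} applies and proves both statements.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:C}]
By Section \ref{s:descent}, $\psi$ is bijective for large ind-smooth local rings. On local rings, $K_n$ and $H^n_\mot(-,\Z(n))$ are left Kan extended from the functors $K_n$ and $H^{n,n}$ on essentially smooth local $\Z$-algebras \cite{LM}, \cite[Corollary 2.12]{Bo2}. Resolve $A$ by ind-smooth local rings that map onto it by henselian surjections. These rings have the same residue field as $A$, and the theorem follows by taking coequalizers.
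\end{proof}

\section{Witt $K$-theory}\label{s:witt}

In this section $R$ is a large essentially smooth local ring with finitely generated fraction field $E$. By \cite{Mo2,Ca}, $\KW_n(E)=I^n(E)$, and $\eta$ acts as the inclusion $I^{n+1}(E)\subset I^n(E)$.

The \emph{support} of a symbol $[a_1]\cdots[a_m]$ is the set of orderings of $E$ in which all $a_i$ are negative. The \emph{signature} is the ring homomorphism that takes a symbol to the characteristic function of its support and takes $\eta$ to $-2$. It is injective on $\KW_m(E)$ for $m\gg0$, since $I^m(E)$ is then torsion-free, or zero if $E$ has no orderings \cite{AE}.

\begin{theorem}\label{th:W}
The map $\KW_*(R)\to\KW_*(E)$ is injective. For $m\gg0$, let a set of orderings be defined by prescribing the signs of finitely many units of $R$. Then its characteristic function is the signature of an element of $\KW_m(R)$.
\end{theorem}

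The ring $\KW_*(R)$ is commutative. In it $[a^2]=0$ and $[a]+[-a]=[-1]$, and in positive degrees it is additively generated by symbols. For $\sigma\in\KW_*(R)$ let
\[G(\sigma)=\{c\in R^\times:\sigma[c]=0\}.\]
This is a group containing the squares, and $\sigma[bc]=\sigma[b]$ for $c\in G(\sigma)$.

For a unit $u=1-4\alpha$ put $N_u=x^2+xy+\alpha y^2$. Let $(\sigma_0,q_0)$ be $(1,x^2)$ or $([u],N_u)$. To the symbol $\sigma=\sigma_0[b_1]\cdots[b_j]$ attach the quadratic form
\[q=q_0\otimes\la1,-b_1\ra\otimes\dots\otimes\la1,-b_j\ra=q_0\perp q'.\]
It is a sum of $2^j$ blocks similar to $q_0$. Call a vector of $q$ or of $q'$ \emph{general} if its component in each nonempty set of blocks has invertible value.

\begin{lemma}\label{lm:round}\leavevmode
\begin{itemize}
\item[(1)] The invertible values of $x^2-ay^2$ lie in $G([a])$, and those of $N_u$ lie in $G([u])$.
\item[(2)] If $w$ is a general vector of $q$, then $q(w)\in G(\sigma)$.
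\item[(3)] If $j\geq1$ and $w'$ is a general vector of $q'$, then $\sigma=\sigma_0[-q'(w')]\tau$ for some symbol $\tau$.
\end{itemize}
\end{lemma}
\begin{proof}
(1) Both forms are norms of quadratic algebras, so every invertible value is a ratio of values at generic vectors. For units $x,y$ we have $[a]=[ay^2/x^2]$, and the first claim is the Steinberg relation. For $c=N_u(x,y)$ we have $uy^2=(2x+y)^2-4c$. So $u\in G([c])$ by the first claim.

(2) Use induction on $j$. Write $\sigma=\bar\sigma[b_j]$ and $q(w)=c-b_jd$ with $c,d\in G(\bar\sigma)$. Then $\sigma=\bar\sigma[b_jd/c]$, and the Steinberg relation applies.

(3) Let $c$, $d$ and $s=c+d$ be units. Then $[cs][ds]=0$ and $[cs][-cs]=0$. Hence $[cs][-cd]=0$, and
\[[s][-cd]=[c][-cd]=[c][d].\]
For $j=1$ the claim follows from (1). For $j>1$ write $-q'(w')=c+b_jd$. By induction $\bar\sigma=\sigma_0[c]\bar\tau$, and by (2) $d\in G(\bar\sigma)$. So $\sigma=\sigma_0\bar\tau[c][b_jd]$, and the displayed identity finishes the proof.
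\end{proof}

Call a symbol \emph{quadratic} if one of its entries lies in $1+4R$.

\begin{lemma}\label{lm:quad}
For $m\gg0$ the group $\KW_m(R)$ is generated by quadratic symbols.
\end{lemma}
\begin{proof}
If $2\in R^\times$, every symbol is quadratic. Let the residue field $\kappa$ have characteristic $2$. Let $J$ and $J'$ be the ideals generated by $[1+2R]$ and $[1+4R]$.

We first show that $J^3\subset J'$. Let $x$, $y$ and $x-y$ be units. The products $\sigma=[1-2x][1-2y]$ generate $J^2$. The identity \eqref{eq:three} with $s=2x$ and $s'=2y$ shows that $y/x\in G(\sigma)$. Modulo $J'$, the element $\sigma$ does not change if $y$ is replaced by $y(1+2z)$. Hence $\sigma[1+2z]\in J'$.

It remains to show that $\KW_{r+1}(R)\subset J$ for some $r$. As $E$ is finitely generated, the residue field of the base has finite transcendence degree over $\mathbb F_2$. So $\bar R=R/2R$ is finite over its subring of squares $\bar R^2$. Put $r=\dim_\kappa\Omega_{\bar R}\otimes\kappa$. Factoring the entries one after another, we reduce to symbols $[a_1]\cdots[a_r][b]$ in which the $da_i$ span $\Omega_{\bar R}\otimes\kappa$. Then $\bar R$ is finite, radicial and unramified over $\bar R^2[a_1,\dots,a_r]$, so the two rings are equal.

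Thus $b\equiv q(w)$ modulo $2$, where $q$ is the form attached to $[a_1]\cdots[a_r]$ with $q_0=x^2$. Modulo $2$, the form $q$ is the squaring map of the algebra $\bar R[X_1,\dots,X_r]/(X_i^2-a_i)$, so it is multiplicative. Hence $b$ is congruent to a ratio of values at general vectors, and Lemma \ref{lm:round}(2) applies.
\end{proof}

We use the Grothendieck--Serre conjecture for split special orthogonal groups, proved by \v Cesnavi\v cius \cite[Theorem 1.2]{Ce}. It says that over a semi-local ring of a smooth scheme over a field or a Dedekind domain, a generically hyperbolic nonsingular quadratic form is hyperbolic.

\begin{lemma}\label{lm:div}
Let $\chark E\neq2$, and let $\sigma=[u][b_1]\cdots[b_j]$, $j\geq1$, have the form $q=N_u\perp q'$. Let $u'=1-4\alpha'$ be a unit and $R'=R[X]/(X^2-X+\alpha')$. If $q$ is hyperbolic over $R'\otimes_RE$, then $\sigma=[u']\sigma'$ for some symbol $\sigma'$.
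\end{lemma}
\begin{proof}
Let $b_q$ be the polar form. By \cite{Ce}, $q$ is hyperbolic over $R'$. Its isotropic vectors therefore have a rational parametrization, and we can choose one, say $z$, with $c_0=b_q(z,\bar z)$ invertible. The vectors $\lambda z+\bar\lambda\bar z$, $\lambda\in R'$, form a subform $c_0N_{u'}$ of $q$.

The Pfister form $q\perp-c_0q$ is isotropic. So it is hyperbolic over $E$, and then over $R$. Witt cancellation \cite[Ch.~III]{Bae} gives $c_0q\simeq q$, so $q$ contains $N_{u'}$. By Witt's extension theorem \cite[Ch.~III]{Bae}, we may assume that the vector $(1,0)$ of $N_{u'}$ is the vector $e=(1,0)$ of $N_u$. Thus there is a vector $w$ with $b_q(e,w)=1$ and $q(w)=\alpha'$.

This $w$ is a primitive isotropic vector of $q-\alpha'b_q(e,-)^2$. That form is the sum of $q'$ and a binary form of discriminant $uu'$. So it is nonsingular of rank $\geq4$, and its quadric is rational with geometrically integral fibres. Move $w$ generically on the quadric and rescale it. We may then assume that $w=((x,y),w')$ with $2x+y=1$, $y$ invertible and $w'$ general.

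Put $c=-q'(w')$. Then $N_u(x,y)=\alpha'+c$, which gives $u'=uy^2+4c$. By Lemma \ref{lm:round}(1), $u'/(uy^2)\in G([-cu])$. Hence $[u'][-cu]=[u][-cu]=[u][c]$. By Lemma \ref{lm:round}(3), $\sigma=[u][c]\tau$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:W}]
Let $x\in\KW_n(R)$ die over $E$. By Theorem \ref{th:NS}, its image in $\KW_n(R)/\eta=\KM_n(R)/2$ is zero. So $x=\eta y$, and $y$ dies over $E$ because $\eta$ is injective there. It is therefore enough to prove injectivity in large degrees.

If $\chark E=2$, quadratic symbols vanish, and Lemma \ref{lm:quad} finishes the proof. Otherwise let $u'\in\{-3,-7\}$ be invertible in $R$, and put $\rho=[u']$. Choose $m_0\geq2$ such that the signature is injective on $I^{m}(E)$ and $I^m(E(\sqrt{u'}))=0$ for all $m\geq m_0$.

(i) \emph{A quadratic symbol of degree $\geq m_0$ with empty support is zero.} This is Lemma \ref{lm:div} with $\alpha'=0$.

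(ii) \emph{A quadratic symbol $\sigma$ of degree $>m_0$ equals $\rho\sigma'$ with $\sigma'$ quadratic.} Lemma \ref{lm:div} gives $\sigma=\rho[a]\tau$. If $2\notin R^\times$, the unit $a'=1+4(a+a^{-1})$ has the same sign as $a$ in every ordering. By (i), $\rho\tau[aa']=0$, so $\sigma=\rho[a']\tau$.

(iii) \emph{A quadratic symbol of degree $m>2m_0$ is determined by its support.} By (ii) it equals $\rho^{m-m_0}\tau$ with $\tau$ quadratic of degree $m_0$. Let $\tau'$ be another quadratic symbol of degree $m_0$ with the same support. For each entry $b$ of $\tau'$, (i) gives $\tau[bu']=0$, that is, $\tau[b]=\tau\rho$. Hence $\tau\rho^{m_0}=\tau\tau'=\tau'\rho^{m_0}$.

(iv) In the notation of (ii), every unit $a$ gives $\sigma=\sigma'[-1]=\sigma'[a]+\sigma'[-a]$. The first equality holds by (i).

Now fix $m\gg0$ and a combination $x$ of quadratic symbols of degree $m$. By (iv) we can split each symbol according to the signs of all the units that occur. Then $x$ becomes a combination of quadratic symbols whose supports are equal or disjoint. If the signature of $x$ vanishes, (i) and (iii) give $x=0$. With Lemma \ref{lm:quad} this proves injectivity. Splitting $\rho^m$ in the same way proves the second assertion.
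\end{proof}

\section{Proof of the isomorphism $\MW_n\simeq H^0(\Z F(\Delta^\bullet,\Gm^{\wedge n}))$}\label{s:main}

In this section we construct the homomorphism $\Psi$ and prove that it is injective. Its surjectivity is proved in Section \ref{s:moving}.

\begin{proof}[Proof of Theorem \ref{th:A}]
By Section \ref{s:descent} we may assume that $R$ is large. Lemma \ref{lm:Psi} gives a ring homomorphism $\Psi\colon\MW_{\geq0}(R)\to\F_*(R)$. It is injective by Lemmas \ref{lm:inj1} and \ref{lm:inj2}, and surjective by Proposition \ref{pr:sur}.
\end{proof}

\begin{lemma}\label{lm:exchange}
Let $B$ be a ring, $g\in B[t]$ monic of positive degree, $D\in B[t]$ comaximal with $g$, and $m>\deg D$. For $y(t,\lambda)\in\F_*(B[t,\lambda,1/\lambda D])$ we have
\[\Tr_{g^m+D}\,y(t,g(t))=\Tr_g\Tr_{\lambda^m+D}\,y(t,\lambda).\]
\end{lemma}
\begin{proof}
Consider the pair of functions $(g(t)-s\lambda,\ \lambda^m+D(t))$ on the $(t,\lambda)$-plane over $B[s]$. Give $t$ weight $1$, and give $\lambda$ a weight strictly between $\deg D/m$ and $1$. The leading terms are then $t^{\deg g}$ and $\lambda^m$, so the zero locus is finite over $B[s]$. On it $\lambda$ and $D$ are invertible, because if one of them vanishes at a point then $\lambda=D=g=0$ there.

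Composing with $y$ gives a homotopy. At $s=0$ it is the right side. At $s=1$ substitute $\lambda+g(t)$ for $\lambda$. By (H2) the framing becomes $(-\lambda,g^m+D)$, and then $(g^m+D,\lambda)$. This is the left side.
\end{proof}

Put $\pf a=\la a\ra-1\in\F_0(B)$.

\begin{lemma}[Steinberg relation]\label{lm:St}
Let each of $u$ and $v$ denote $[-]$ or $\pf-$. If $a$ and $1-a$ are units of a ring $B$, then $u(a)v(1-a)=0$ in $\F_*(B)$.
\end{lemma}
\begin{proof}
Put $y=u(t)v(1-t)$ and $f=(t-1)^3+(1-a)^{-2}t(t-a)$. Since $u(1)=0$, Lemma \ref{lm:exchange} with $g=t-1$ gives $\Tr_f(\la t-a\ra y)=0$. The polynomial $(t-a)f$ is congruent to $t^4+a(1-t)$ modulo $t(1-t)$. Since $v(1)=0$, (T2) and Lemma \ref{lm:exchange} with $g=t$ give $\Tr_{(t-a)f}\,y=0$. Now (T1) gives $\la f(a)\ra y(a)=0$.
\end{proof}

\begin{lemma}\label{lm:Psi}
For a large semi-local ring $B$ there is a ring homomorphism $\Psi\colon\MW_{\geq0}(B)\to\F_*(B)$ with $\Psi[a]=[a]$ and $\Psi\la a\ra=\la a\ra$.
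\end{lemma}
\begin{proof}
Comparing $\Tr_{t(t-a)}1$ with $\Tr_{t(t-1)}1$ gives $\la a\ra+\la-a\ra=h$, that is, $h\pf a=0$. We claim that
\begin{equation}\label{eq:log}
[ab]=[a]+\la a\ra[b].
\end{equation}
In $H^0(\Z F(\Delta^\bullet_B,\Gm))$ let $(b)$ be the class of the point $b$, so that $[b]=(b)-(1)$. Let $T_a$ be the translation by $a$. Let $Q(b)$ be the class of $(Z(f),f,t)$ for a monic quadratic $f$ with $f(0)=b$; it depends only on $b$.

If $1-b$ is a unit, take $f=(t-b)(t-1)$. By Lemma \ref{lm:St},
\[Q(b)=\la b-1\ra[b]+h\cdot(1)=\la-1\ra[b]+h\cdot(1).\]
Rescaling $t$ by $a$ and using (H3) gives $Q(a^2b)=\la a\ra T_aQ(b)$. Hence $T_a^2\delta=\la a\ra T_a\delta$ for $\delta=(b)-(b')$ with generic $b,b'$. So $T_a\delta=\la a\ra\delta$. Every difference of points has a translate of this kind, and \eqref{eq:log} follows on taking $b'=1$.

The group $\MW_n(B)$ is presented by the monomials $\eta^m[a_1]\cdots[a_{m+n}]$ and the multiples of the defining relations \cite[Lemma 3.4]{Mo}. Send such a monomial to $\pf{a_1}\cdots\pf{a_m}[a_{m+1}]\cdots[a_{m+n}]$. By \eqref{eq:log}, $\pf a[b]=[a]\pf b$. So the result does not depend on which $m$ entries carry the brackets $\pf-$. The defining relations now follow from Lemma \ref{lm:St}, from \eqref{eq:log}, from $\la ab\ra=\la a\ra\la b\ra$ and from $h\pf a=0$.
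\end{proof}

The composite of $\Psi$ with $\F_*(B)\to\St_*(B)$ is the homomorphism of \S\ref{ss:not}, since the two agree on generators.

\begin{lemma}\label{lm:inj1}
For a large ind-smooth local ring $R$, the map $\MW_*(R)\to\St_*(R)$ is injective. In particular $\Psi$ is injective.
\end{lemma}
\begin{proof}
By Section \ref{s:descent} we may assume that $R$ is as in Section \ref{s:witt}. Let $x$ lie in the kernel. Its image in $H^{n,n}(R)$ vanishes, so $x=\eta y$ by Theorem \ref{th:NS}. By Morel's theorem $x$ dies in $\MW_*(E)$. Hence $y$ dies in $\KW_*(E)$, where $\eta$ is injective. By Theorem \ref{th:W}, $y$ is a multiple of $h$. So $x=0$.
\end{proof}

\begin{lemma}\label{lm:inj2}
For a large regular local ring $R$ with $2\in R^\times$, the map $\Psi$ is injective.
\end{lemma}
\begin{proof}
Rings containing a field are ind-smooth, so let $R$ have mixed characteristic.

Choose a henselian surjection $\tilde R\to R$ with kernel $I$, where $\tilde R$ is ind-smooth and local. The elements of $1+I$ are squares. Hence $\KW_*(\tilde R)=\KW_*(R)$, and the Witt rings $W(\tilde R)$ and $W(R)$ agree. Theorem \ref{th:W} and Section \ref{s:descent} show that $\KW_n(\tilde R)\to W(\tilde R)$ is injective. So $\KW_n(R)\to W(R)$ is injective. As in Lemma \ref{lm:inj1}, now with Theorem \ref{th:C}, we find that
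\[\MW_n(R)\to W(R)\times H^n_\mot(R,\Z(n))\]
is injective. The first component factors through $\St_n(R)$, since Witt groups are representable \cite{Ho}. It remains to factor the second through $\F_n(R)$.

Framed correspondences of level $N$ to $\Gm^n$, taken modulo the congruences in (H1), are represented by a smooth $\Z$-scheme $M$ \cite[Theorem 5.1.5]{EHKSY}. The Gysin transfer of $\psi\{g_1,\dots,g_n\}$ from the universal support is a class in $H^{n,n}(M)$. Pulling it back, we attach a class in $H^n_\mot(B,\Z(n))$ to every framed correspondence over every ring $B$. This assignment is additive, is compatible with stabilization, and has the expected value on symbols, because these identities can be checked on smooth parameter schemes. So it suffices to show that $H^n_\mot(R[t],\Z(n))=H^n_\mot(R,\Z(n))$.

Let $C$ be the summand of $\Z(n)^\mot(R[t])$ complementary to $\Z(n)^\mot(R)$. Its cohomology is torsion, by the Adams decomposition \cite[Theorem A]{Bo1} and the homotopy invariance of $K$-theory. Let $\ell$ be a prime, and let $X$ be $\operatorname{Spec}R$ or $\A^1_R$. The \'etale and syntomic comparisons of \cite[Theorem A]{Bo1}, together with \cite[Theorem 1.8]{BM}, give
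\[H^{n-1}_\mot(X,\Z/\ell(n))\simeq H^{n-1}_{\text{\'et}}(X[1/\ell],\mu_\ell^{\otimes n}).\]
The right side is homotopy invariant, so $H^{n-1}(C/\ell)=0$. Thus $H^n(C)$ is also torsion-free, and it vanishes.
\end{proof}

\section{The zeroth stable motivic homotopy group}\label{s:sphere}

In this section we prove Theorem \ref{th:B}. We use the following recent results.
\begin{itemize}
\item[(BH1)] Over every scheme, $H\Z\simeq\mathrm{MGL}/(a_1,a_2,\dots)$, where the $a_i\in\pi_{2i,i}\mathrm{MGL}$ are generators of the Lazard ring \cite[Theorem 7.2]{BH}.
\item[(BH2)] Over a field $k$ of characteristic $p$, $\pi_{**}\Sph^\wedge_p\simeq\operatorname{Ext}(BP_{2*}BP)\otimes_{\Z[\eta]}\MW_*(k)^\wedge_p$ \cite[\S1.2]{BH}.
\item[(R)] Let $i$ be the closed point of a discrete valuation ring of mixed characteristic. The purity map $\Sigma^{-2,-1}\Sph\to i^!\Sph$ becomes an equivalence after inverting $\eta$ \cite[Corollary 5.10]{Ro}.
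\end{itemize}

Let $Q$ be the cofibre of $\Sph/\eta\to\mathrm{MGL}\to H\Z$. The Schubert stratification builds $\mathrm{MGL}$ from $\Sph/\eta$ and spheres $S^{2j,j}$ with $j\geq2$. By (BH1), the cofibre of the second map is built from the spectra $\Sigma^{2j+1,j}\mathrm{MGL}$ with $j\geq1$. Hence
\begin{equation}\label{eq:cells}
Q\text{ is built by colimits and extensions from spheres }S^j\wedge\Gm^{\wedge w}\text{ with }j\geq2.
\end{equation}
The next two lemmas are direct consequences of the cited results.

\begin{lemma}\label{lm:purity}
The purity map in \textup{(R)} is an equivalence.
\end{lemma}
\begin{proof}
Let $D$ be its cofibre. It is bounded below, by stable connectivity over discrete valuation rings \cite{DKO2}. The functor $i^!$ preserves colimits, and $H\Z$ is cellular and satisfies purity \cite{Sp}. So $D\wedge H\Z=0$.

Put $D'=D/\eta$. Then $D'/\eta\simeq\Sigma^{-1}D'\wedge Q$. By \eqref{eq:cells}, $\eta$ is surjective on the lowest homotopy sheaves of $D'$. But $\eta^2$ kills these sheaves. So $D'=0$, and $D=D[\eta^{-1}]=0$ by (R).
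\end{proof}

\begin{lemma}\label{lm:vanish}
Let $k$ be a field of finite transcendence degree over $\mathbb F_p$. Then $\pi_1(\Sph/2)_m(k)=0$ for $m\gg0$.
\end{lemma}
\begin{proof}
Let $p=2$. For $m\gg0$ we have $I^m(k)=0$, and $\KM_m(k)$ is uniquely $2$-divisible \cite{GL}. So $\MW_m(k)^\wedge_2=0$. In our grading the Ext groups in (BH2) lie in degrees $m\leq0$, and the claim follows.

Let $p$ be odd. The slice filtration on this group is finite \cite[Theorem 4]{Le}. The slices of $\Sph/2$ are built from spectra $\Sigma^{a,b}H\Z/2$ with $a\geq b\geq0$ \cite[\S2]{RSO}. They contribute groups $H^{a+m-1,b+m}(k;\Z/2)$. These vanish as soon as $m-1$ exceeds the $2$-cohomological dimension of $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:B}]
By Section \ref{s:descent} we may assume that $R$ is as in Section \ref{s:witt}. Lemma \ref{lm:inj1} lets us view $\MW_*(R)$ as a subring of $\St_*(R)$. We first prove the theorem for $R$ containing a field and then in mixed characteristic; the same steps serve for both.

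\emph{Step 1: the negative groups vanish.} If $R$ contains a field, the homotopy groups of $\Sph$ and $\Sph/2$ over $R$ inject into those over $E$. In mixed characteristic the same holds for $R[1/\varpi]$ and for $R/\varpi$, where $\varpi$ is a uniformizer of the base. These statements are part of the acyclicity of Cousin complexes on fibres \cite[\S1.2]{DKO2}. So the negative groups of all these rings vanish by Morel's theorem. Lemma \ref{lm:purity} gives an exact sequence
\begin{equation}\label{eq:loc}
\pi_{i+1}(\Sph)_n(R[1/\varpi])\xrightarrow{\partial}\pi_{i+1}(\Sph)_{n-1}(R/\varpi)\to\pi_i(\Sph)_n(R)\to\pi_i(\Sph)_n(R[1/\varpi]).
\end{equation}
The group $\St_{n-1}(R/\varpi)$ is generated by symbols, by the case of rings containing a field. Symbols lift to $R$, and $\partial([\varpi]y)=\pm\bar y$. So $\partial$ is onto for $i=-1$, and $\pi_i(\Sph)_*(R)=0$ for all $i<0$.

\emph{Step 2: reduction modulo $\eta$.} By Step 1 and \eqref{eq:cells}, $\pi_i(Q)_*(R)=0$ for $i\leq1$. Hence $\St_n(R)/\eta\St_{n+1}(R)=H^{n,n}(R)$. By Theorem \ref{th:NS},
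\begin{equation}\label{eq:eta}
\St_n(R)=\MW_n(R)+\eta^j\St_{n+j}(R)\qquad\text{for all }j\geq0.
\end{equation}

\emph{Step 3: the kernel to the generic point.} Let $N_m$ be the kernel of $\St_m(R)\to\St_m(E)$. We claim that $\eta N_m=0$ for $m\gg0$. If $R$ contains a field, then $N_m=0$. Otherwise $N_m$ is the image of $\pi_1(\Sph)_{m-1}(R/\varpi)$ in \eqref{eq:loc}. For $m\gg0$ this group is $2$-divisible, by Lemma \ref{lm:vanish} and the injectivity in Step 1. Since $4\eta=0$ over $\mathbb F_p$, the claim follows.

\emph{Step 4: large degrees.} Let $y\in\St_m(R)$ with $m\gg0$. The signature of its image in $\KW_m(E)$ is a bounded function on the orderings of $E$. By \eqref{eq:eta} it is congruent, modulo any given power of $2$, to the signature of an element of $\MW_m(R)$. Taking this power large, we see that the function depends only on the signs of finitely many units of $R$.

By Theorem \ref{th:W} there is $x\in\MW_m(R)$ with the same signature. Then $y-x$ maps into $h\MW_m(E)$. So $\eta(y-x)\in N_{m-1}$, and $\eta^2y=\eta^2x$ by Step 3. Together with \eqref{eq:eta} this gives $\St_n(R)=\MW_n(R)$ for all $n$.
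\end{proof}

\section{Moving lemma}\label{s:moving}

In this section we prove that $\Psi$ is surjective. No regularity is needed.

\begin{proposition}\label{pr:sur}
For every large local ring $B$ the map $\Psi\colon\MW_n(B)\to\F_n(B)$ is surjective.
\end{proposition}
\begin{proof}
By Lemma \ref{lm:etale}, the group $\F_n(B)$ is generated by transfers $\Tr_f(\la w\ra[g_1]\cdots[g_n])$. These lie in $\im\Psi$ by Lemma \ref{lm:BT}.
\end{proof}

\begin{lemma}\label{lm:etale}
Over a large local ring $B$, the class of every framed correspondence to $\Gm^n$ is a difference of classes of the form $(Z(f),wf,g)$, with $f\in B[t]$ monic and $w$ invertible on $Z(f)$.
\end{lemma}
\begin{proof}
Let $(Z,\varphi,g)$ have level $N$ and nonempty support with ideal $I$. By (H1) we may take the $g_j$ to be polynomials. Put $G=\prod g_j$; it is nonzero modulo $\fm$. Choose generators $h_k$ of $I^2$. Again by (H1), we may assume that $\varphi_i=t_i^d+(\text{terms of lower degree})$ with $d$ large.

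We may add to $\varphi_i$ any sum $\sum h_kr_{ik}$ with $\deg r_{ik}\leq1$. These perturbations realize every $1$-jet at each geometric point of the closed fibre outside $Z$. At such a point, the vanishing of $\varphi$ is $N$ conditions on the $r_{ik}$, and the vanishing of the Jacobian is one more. Also $Z(G)$ has dimension at most $N-1$ in the closed fibre. So for a generic choice $Z(\varphi)=Z\amalg Z'$ is finite and flat, the part $Z'$ is \'etale, and $G$ is invertible on $Z(\varphi)$.

The homotopy $\varphi_i+sGr_i$ with $\deg r_i\leq1$ has finite support disjoint from $Z(G)$. By the same count, its support at $s=1$ is \'etale for generic $r_i$. Hence $(Z,\varphi,g)=(Z(\varphi),\varphi,g)-(Z',\varphi,g)$ is a difference of classes with \'etale supports.

Now let $Z$ be \'etale. We argue as in \cite[Lemma 4.10]{Nes}. After a generic substitution $t_1\mapsto t_1+\sum_{i>1}c_it_i$, we have $\cO(Z)=B[t_1]/f$. Substitutions $t_i\mapsto t_i+p_i(t_1)$ then move $Z$ to the first axis. Modulo $I^2$ we have $\varphi=M\cdot(f,t_2,\dots,t_N)$ with $M\in GL_N(\cO(Z))$. Since $\cO(Z)$ is semi-local, $M$ is a product of elementary matrices and $\operatorname{diag}(w,1,\dots,1)$. By (H1) and (H2) the class is $(Z(f),wf,g)$.
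\end{proof}

\begin{lemma}\label{lm:BT}
Let $B$ be a large semi-local ring and $f\in B[t]$ monic. Then $\Tr_f$ maps the image of $\Psi$ over $\cO_f$ into the image of $\Psi$ over $B$.
\end{lemma}
\begin{proof}
Call a polynomial \emph{split} if it is a product of pairwise comaximal monic linear factors. For split $f$ the lemma follows from (T1). We use induction on $d=\deg f$, for all $B$ at once. Let $d\geq2$.

We first factor the entries, following an idea of Gabber \cite[Appendix]{Ke1}. Write each entry modulo $f$ as a product of three units, two of them chosen generically. Any two of the factors are then independent generic elements of $B[t]/f$. So the factors are represented by pairwise comaximal polynomials of degree $d-1$ with invertible leading coefficients. By (T3) and \eqref{eq:log}, it suffices to treat $\Tr_fy$, where $y$ is a polynomial in constant symbols and in $[g_j]$ and $\la g_j\ra$. Here $g_1,\dots,g_r$ are monic of degree $d-1$, and comaximal with $f$ and with each other. Put $G=g_1\cdots g_r$.

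Let $c_j$ be polynomials of degree $<d-1$, invertible modulo $g_j$, to be chosen below. Define successively
\[D_j=c_j\,ff_1\cdots f_{j-1}\,G/g_j,\qquad f_j=g_j^{m_j}+D_j.\]
The exponents $m_j>\deg D_j$ are even, positive and independent of the choice of the $c_i$. The polynomial $f_j$ is congruent to the square $g_j^{m_j}$ modulo $f$, modulo $f_i$ for $i<j$, and modulo $g_i$ for $i\neq j$. So for $F=ff_1\cdots f_r$, (T1) and (T3) give
\[\Tr_Fy=\Tr_fy+\sum_j\Tr_{f_j}\bigl(\la ff_1\cdots f_{j-1}\ra y\bigr).\]

By Lemma \ref{lm:exchange}, the $j$-th summand is $\Tr_{g_j}\Tr_{\lambda^{m_j}+D_j}y_j$. Here $y_j$ is a polynomial in symbols of $\lambda$ and of units of $\cO_{g_j}$. By (T2) we may replace $\lambda^{m_j}+D_j$ by a split polynomial over $\cO_{g_j}$ with the same constant term. So the inner transfer lies in $\im\Psi$. By induction on $d$, so does the summand.

Finally, modulo $g_j$ the polynomial $F$ is $c_j$ times a unit that does not depend on the $c_i$. We can therefore choose the $c_j$ so that $F$ is congruent modulo $G$ to a split polynomial of the same degree that is comaximal with $G$. Then $\Tr_Fy\in\im\Psi$ by (T2), and hence $\Tr_fy\in\im\Psi$.
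\end{proof}

\end{document}
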